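# ε-t-Nets for Half-Spaces Below the Exponent d/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known bounds on Mnets for half-spaces in $\mathbb R^d$, on Zarankiewicz's problem for half-spaces, and on several basic geometric algorithms all involve the exponent $\lfloor d/2\rfloor$ of the Upper Bound Theorem. We show that the extremal problem behind them has exponent $\sqrt d$, up to logarithmic factors. If an $\epsilon$-fraction of the pairs formed by a set of points and a set of half-spaces are containments, then some complete bipartite subgraph has an $\Omega_d(\epsilon^\beta)$-fraction of all pairs, where $\beta=O(\sqrt d\log^{3/2}d)$. No exponent below $\sqrt{d/2}$ is possible.

Consequently, any $\Omega_d(t\epsilon^{-\beta})$ points have an $\epsilon$-$t$-net for half-spaces of size $O_d(\epsilon^{-\beta}\log\frac1\epsilon)$. We also compute Euclidean minimum spanning trees, bichromatic closest pairs and diameters in fixed dimension $d$ in expected time $n^{2-\Omega(1/(\sqrt d\log^{3/2}d))}$. For large $d$ this improves the bound $n^{2-\Theta(1/d)}$ of Agarwal, Edelsbrunner, Schwarzkopf and Welzl (1991).

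## 1 Introduction

### 1.1 Preliminaries

**ε-t-nets, Mnets.** Alon, Jartoux, Keller, Smorodinsky and Yuditsky [2] define an *$\epsilon$-$t$-net* of an $n$-vertex hypergraph to be a family of $t$-sets of vertices with a member inside every hyperedge of size at least $\epsilon n$. The case $t=1$ gives the $\epsilon$-nets of Haussler and Welzl [13]. The case $t=\Theta(\epsilon n)$ gives the Mnets of Mustafa and Ray [22].

**Containment graphs.** Let $P$ be a finite family of points in $\mathbb R^d$ and $H$ a finite family of half-spaces. Give them positive probability weights $\mu$ and $\nu$, and put $w=\mu\otimes\nu$. Their *containment graph* is $E=\{(p,h):p\in h\}$, and its *density* is $w(E)$. A *block* is a nonempty product $P'\times H'$. A *biclique* is a block contained in $E$.

### 1.2 The problem

For half-spaces and large $t$, two bounds on $\epsilon$-$t$-nets are available.

- The main theorem of [2] gives size $O_{d,t}(\frac1\epsilon\log\frac1\epsilon)$, but requires $n=\Omega_d((t/\epsilon)^d)$.
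- Mnets require only $n=\Omega_d(t/\epsilon)$, but have size $O_d(\epsilon^{-\lfloor d/2\rfloor})$ [9, 22].

Either way, an exponent linear in $d$ appears. The authors of [2] ask what can be done for smaller $n$. A $t$-set together with the half-spaces containing it is a biclique, which leads to the following question.

**Problem.** What is the least $\beta$ such that every containment graph in $\mathbb R^d$ of density $\epsilon$ has a biclique of weight $\Omega_d(\epsilon^\beta)$?

**Motivation.** Keller and Smorodinsky [17] showed that $\epsilon$-$t$-nets control Zarankiewicz's problem. For $n$ points and $n$ half-spaces with no $K_{t,t}$, Chan and Har-Peled [8] proved that there are $O_{d,t}(n^{2-2/(\lfloor d/2\rfloor+1)})$ containments. The same kind of exponent governs the time needed to detect a containment [21]. It also appears in the $O(n^{2-2/(\lceil d/2\rceil+1)+\eta})$ bound, for any $\eta>0$, for Euclidean minimum spanning trees [1].

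**Related work.** To our knowledge, the best previous upper bound on $\beta$ is $\lfloor d/2\rfloor+O(1)$, from shallow cuttings [21]. Lower bounds of order $\sqrt d$ come from squaring the equation of a hyperplane, a lifting that Erickson [10] used for half-space emptiness.

Square roots of the rank also occur for Boolean and nonnegative integer matrices [15, 19]. Those results rely on bounded or integer entries. Here the coordinates are arbitrary real numbers.

### 1.3 Results

**Notation.** Throughout, $d\ge2$, and $\beta=\beta(d)=O(\sqrt d\log^{3/2}d)$ is an integer fixed in Section 3. We put $\theta=1/\beta\le1/4$.

**Large bicliques and small nets.**

**Theorem 1.** *There is $c_d>0$ such that every containment graph in $\mathbb R^d$ of density $\epsilon>0$ has a biclique of weight at least $c_d\epsilon^\beta$. For $d\ge5$, this is false for every exponent below $\sqrt{d/2}$.*

**Theorem 2.** *Let $0<\epsilon\le\frac12$. Every set of $n\ge t/(c_d\epsilon^\beta)$ points in $\mathbb R^d$ has an $\epsilon$-$t$-net for half-spaces of size $O_d(\epsilon^{-\beta}\log\frac1\epsilon)$. The exponent $\beta$ cannot be replaced by $o(\sqrt d)$.*

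**Zarankiewicz's problem and geometric algorithms.**

**Corollary 3.** *A $K_{t,t}$-free containment graph of $n$ points and $n$ half-spaces in $\mathbb R^d$ has $O_d(t^\theta n^{2-\theta})$ edges.*

**Theorem 4.** *Fix $d$. On a real RAM, one can decide in deterministic time $O(n^{2-\theta/2})$ whether one of $n$ points in $\mathbb R^d$ lies in one of $n$ open half-spaces. A bichromatic closest pair, the diameter and a Euclidean minimum spanning tree of $n$ points in $\mathbb R^d$ can be computed in expected time $O(n^{2-1/(2\beta(d+1))})$.*

**Dense blocks.** All the upper bounds follow from one statement.

**Theorem 5.** *There is $\delta=\delta(d)>0$ with the following property. For every containment graph $E$ in $\mathbb R^d$ and every probability distribution $\pi$ on $E$, some block $B$ satisfies*
$$\pi(B)\ge w(B)^{1-\theta}\qquad\text{and}\qquad w(E\cap B)\ge\delta\,w(B).$$

Here is the idea. Imagine that the points sample a smooth $k$-dimensional surface and that the half-spaces cut off thin caps. If $k$ is small, partitioning the surface gives an exponent of about $k$. If $k$ is large, a half-space containing $p$ is nearly tangent at $p$. It then nearly satisfies $k$ linear equations, and this gives an exponent of about $d/k$. A similar dimension count underlies Perles's bound for neighborly embeddings of manifolds (see [16]).

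The main work is to find a substitute for tangent spaces in an arbitrary finite configuration. We do this by compactness. The exponents are explicit up to an absolute constant, but $\delta$ and $c_d$ are not.

## 2 Some Preparatory Results

### 2.1 Tools

**Simplicial partitions** (Matoušek [20]). For $R\ge1$, a finite weighted point set in $\mathbb R^k$ can be divided into $O_k(R^k)$ classes, each inside a relatively open simplex, with the following property. For any hyperplane, the classes whose simplices it *crosses* (meets without containing) carry at most a $1/R$ fraction of the weight.

The proof in [20] applies to weighted points once the heavy points are made singleton classes. For equal weights and constant $R$, the partition can be computed in linear time. Note that an affine function has constant sign on a simplex not crossed by its zero set.

**Isotropic position** ([11, 18]; see also [14]). Let $a$ be a finitely supported random nonzero vector in $\mathbb R^D$ that lies in each linear hyperplane with probability less than $1/D$. Then there is an invertible $L$ such that $a'=La/|La|$ is *isotropic*, meaning $\mathbb E\,a'a'^{\mathsf T}=I/D$.

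**Random projections.** Let $\hat P$ be the average of $j$ independent copies of a random orthogonal projection in $\mathbb R^D$ with mean $Q$. For $0<\gamma\le1$,
$$\mathbb E\,\lambda_{\max}\big(Q-(1+\gamma)\hat P\big)\le\frac{2\ln D}{\gamma j}.\tag{1}$$
To see this, iterate the inequality $\mathbb E\operatorname{tr}e^{F+Z}\le\operatorname{tr}e^{F+\log\mathbb Ee^Z}$, valid for symmetric matrices with $F$ fixed [23, Corollary 3.3]. It gives $\mathbb E\operatorname{tr}\exp\big(j(1-e^{-\gamma})Q-j\gamma\hat P\big)\le D$. Now apply Jensen's inequality and $1-e^{-\gamma}\ge\gamma/(1+\gamma)$.

**Information.** We write $\mathrm{KL}$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information, with natural logarithms. If an event has probability $p$ under $\rho$ and $p'$ under $\rho'$, then
$$\mathrm{KL}(\rho\|\rho')\ge p\ln(1/p')-\ln2.\tag{2}$$

### 2.2 Spread distributions

Let $X$ and $A$ be finite sets with probability weights $\mu$ and $\nu$, and let $w=\mu\otimes\nu$. A distribution $\pi$ on $X\times A$ is *$K$-spread* if $\pi(B)\le Kw(B)^{1-\theta}$ for every block $B$. Conditioning on an event of probability $p$ gives a $(K/p)$-spread distribution. By concavity, a union $U$ of $\ell$ disjoint blocks satisfies
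$$\pi(U)\le K\ell^\theta w(U)^{1-\theta}.\tag{3}$$

**Lemma 6.** *Let $(x,a)$ have a $K$-spread law. Let $\xi$ be the class of $x$ in a partition of $X$ into $\ell$ classes. Then*
$$I(\xi;a)\le\frac{\theta\ln\ell+\ln K+1}{1-\theta}.$$

*Proof.* Put $\Lambda=\pi(\xi\times\{a\})/(\mu(\xi)\nu(a))$. Then $I(\xi;a)\le\mathbb E\ln\Lambda$. The event $\ln\Lambda\ge u$ is a union of at most $\ell$ disjoint blocks and has weight at most $e^{-u}$. By (3), its probability is at most $\min(1,K\ell^\theta e^{-(1-\theta)u})$. Integrate over $u\ge0$. ∎

Call a law of $(x,a)$ *$\lambda$-contracting* if $I(U;x)\le\lambda I(U;a)$ for every finitely valued $U$ computed from $a$ and independent randomness. The next proof uses the duality between entropy inequalities and Brascamp–Lieb inequalities [6].

**Lemma 7.** *If $\pi$ is $K$-spread, then there is a $3\theta$-contracting $\rho$ with $\mathrm{KL}(\rho\|\pi)=O_{K,\theta}(1)$.*

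*Proof.* Let $p=1+2\theta$, so that $p(1-\theta)>1$. If $f,g\ge0$ and $\mathbb E_\mu f^p=\mathbb E_\nu g^p=1$, then Markov's inequality gives
$$\mathbb E_\pi f(x)g(a)\le K\int_0^\infty\mu(f>s)^{1-\theta}ds\int_0^\infty\nu(g>s)^{1-\theta}ds\le K',$$
where $K'=K'(K,\theta)$.

For a distribution $\rho$ with marginals $\rho_X$ and $\rho_A$, take $f=(\rho_X/\mu)^{1/p}$ and $g=(\rho_A/\nu)^{1/p}$. The inequality $\mathrm{KL}(\rho\|\pi)\ge\mathbb E_\rho\ln(fg)-\ln\mathbb E_\pi fg$ yields
$$\Psi(\rho):=\mathrm{KL}(\rho_X\|\mu)+\mathrm{KL}(\rho_A\|\nu)-(1+3\theta)\mathrm{KL}(\rho\|\pi)\le p\ln K'-\theta\,\mathrm{KL}(\rho\|\pi).$$
Let $\rho$ maximize $\Psi$. Since $\Psi(\pi)\ge0$, we have $\mathrm{KL}(\rho\|\pi)\le p\ln K'/\theta$.

Averaging $\Psi(\rho(\cdot\mid U))\le\Psi(\rho)$ over $U$ gives $I(U;x)+I(U;a)\le(1+3\theta)I(U;x,a)$. Finally, $I(U;x,a)=I(U;a)$. ∎

### 2.3 Many equations carry much information

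**Lemma 8.** *There is an absolute constant $C_0$ with the following property. Let $D\ge2$, and let $(x,a)$ have a $\lambda$-contracting law, where $a$ is an isotropic unit vector in $\mathbb R^D$. Suppose that each $x$ has an orthogonal projection $P_x$ of rank $\kappa D\ge1$, and that $|P_xa|\le\kappa/100$ always holds. Then $\lambda\ge\kappa/(C_0\ln^3D)$.*

*Proof.* Let $\bar P=\mathbb EP_x$. For a random unit vector $b$ computed from $a$ and independent randomness, put
$$V_t(b)=\mathbb E\,b^{\mathsf T}(\bar P-tP_x)b.$$
We build vectors $b_i$ that keep this quantity large while revealing less and less about $a$. Set
$$s=\lceil\log_2(4D^3\ln(300D))\rceil,\qquad\gamma=\frac1{2s},\qquad j=\lceil20s^2\ln D/\kappa\rceil.$$
It suffices to derive a contradiction from $\lambda\le1/(2j)$.

Let $b_0$ be the nearest point to $a$ in a $(\kappa/100)$-dense subset of the unit sphere of size at most $(300D)^D$. Isotropy gives $\mathbb E\,a^{\mathsf T}\bar Pa=\kappa$, so $V_2(b_0)\ge0.9\kappa$. Also $I(b_0;a)\le D\ln(300D)$.

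Given $b_i$, draw fresh independent samples $x_1,\dots,x_j$ from the conditional law of $x$ given $b_i$. Let $\hat P$ be the average of their projections, and let $Q=\mathbb E[P_x\mid b_i]$. With $t=(1+\gamma)^{s-i-1}\le2$, let $b_{i+1}$ be a top unit eigenvector of $\bar P-t(1+\gamma)\hat P$.

Given $b_i$, the samples are independent of $x$. So (1) gives
$$\begin{aligned}V_t(b_{i+1})=\mathbb E\,b_{i+1}^{\mathsf T}(\bar P-tQ)b_{i+1}&\ge\mathbb E\,\lambda_{\max}\big(\bar P-t(1+\gamma)\hat P\big)-\frac{4\ln D}{\gamma j}\\&\ge V_{t(1+\gamma)}(b_i)-\frac{0.4\kappa}s.\end{aligned}$$
Since $(1+\gamma)^s\le2$, it follows that $V_1(b_s)\ge\kappa/2$.

On the other hand,
$$I(b_{i+1};a)\le I(x_1,\dots,x_j;b_i)\le jI(x;b_i)\le\tfrac12I(b_i;a).$$
Hence $I(b_s;x)\le I(b_s;a)\le1/(4D^2)\le\kappa^2/4$. As $0\le b_s^{\mathsf T}P_xb_s\le1$, Pinsker's inequality gives $V_1(b_s)\le\sqrt{I(b_s;x)/2}<\kappa/2$, a contradiction. ∎

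## 3 Existence of Dense Blocks

This section proves Theorem 5. Fix
$$q=\Big\lceil\sqrt{C_0(d+1)\ln^3(d+1)}\,\Big\rceil,\qquad\beta=4q,\qquad\theta=1/\beta.$$

Choose a block $B$ maximizing $\pi(B)/w(B)^{1-\theta}$. The ratio is at least $1$, and conditioning $\pi$, $\mu$ and $\nu$ on $B$ makes $\pi$ 1-spread. So it suffices to show that a containment graph supporting a 1-spread distribution has density bounded away from zero. Suppose instead that there is a sequence of such graphs with densities tending to $0$.

### 3.1 A minimal counterexample

We take an ultraproduct of this sequence; see [12] for background. We use the following conventions.

- Sets and maps are internal, that is, ultraproducts of ordinary ones. The results of Section 2 transfer to them.
- "Constant" and "finite" mean standard.
- Unless a probability is called internal, it is read in the Loeb measure. Thus *positive* sets have non-infinitesimal probability, and *null* sets have infinitesimal probability.

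We also use three standard facts.

- A Loeb measurable set agrees with an internal subset up to an arbitrarily small error, and with some internal set up to a null set.
- *Saturation:* countably many internal conditions can be met simultaneously if every finite number of them can.
- *Exhaustion:* if every positive set has a positive subset with some property, then finitely many disjoint sets with that property cover all but an arbitrarily small measure.

After a slight shift of the half-spaces, no point lies on a boundary. In homogeneous coordinates, points and half-spaces become vectors $x$ and $a$ of dimension $d+1$. Containment means $\langle a,x\rangle<0$, and otherwise $\langle a,x\rangle>0$. We call the index sets $X$ and $A$, and use the same letter for an index and its vector.

**Definition.** A *model of dimension $D$* consists of a distribution $\pi$ on $X\times A$ that is $K$-spread for some constant $K$, and an assignment of $D$-dimensional vectors, such that:

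1. $\langle a,x\rangle<0$ on the support of $\pi$;
2. $\langle a,x\rangle>0$ for $(\pi_X\otimes\pi_A)$-almost every pair.

Subsets of $X$ and $A$ are measured by the marginals $\pi_X$ and $\pi_A$.

The ultraproduct is a model. Indeed, by spreadness the set where $\pi_X>C\mu$ has $\pi_X$-measure at most $C^{\theta-1}$, and similarly for $A$. Hence $(\pi_X\otimes\pi_A)(E)\le2C^{\theta-1}+C^2w(E)$ for every constant $C$, and $w(E)$ is infinitesimal.

**Fix a model of least dimension $D$.** Conditions 1 and 2 are incompatible in dimension one, so $2\le D\le d+1$. Conditioning on a positive event gives another model. So does a *change of frame* $a\mapsto La$, $x\mapsto L^{-\mathsf T}x$. In every frame we scale the vectors to unit length. All hyperplanes in this section are linear.

**Lemma 9.** *In any frame, suppose that every $x\in X'$ is within $\tau\ge0$ of a proper subspace $W$. Suppose also that $\langle a,x\rangle>4\sqrt D\,\tau$ for $(\pi_X\otimes\pi_A)$-almost every pair in $X'\times A'$. Then $\pi(X'\times A')=0$. The same holds with $X$ and $A$ exchanged.*

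*Proof.* Suppose not. Then $\tau<1/(4\sqrt D)$. Shrink $X'$, keeping the block positive, so that $\langle e,x\rangle\ge1/\sqrt D$ for a fixed signed coordinate vector $e$. Condition on the block.

Let $x'$ and $a'$ be the projections to $W$ of $x$ and of $a-2\sqrt D\,\tau e$. Since $1/(2\sqrt D)\le\langle e,x'\rangle\le1$,
$$\langle a,x\rangle-3\sqrt D\,\tau\le\langle a',x'\rangle\le\langle a,x\rangle.$$
This is a model of smaller dimension. ∎

Taking $\tau=0$ shows that every hyperplane contains only a null part of $X$ and of $A$.

**Connectedness.** Call an event *closed* if, up to $\pi$-null sets, it equals both some $\{x\in X'\}$ and some $\{a\in A'\}$. The closed events form a $\sigma$-algebra.

Suppose this $\sigma$-algebra had no atom. Then for every $\ell$ there would be $\ell$ blocks of probability $1/\ell$ whose sides are pairwise disjoint. One of them would have weight at most $\ell^{-2}$, which contradicts spreadness for large $\ell$.

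We condition on an atom. From now on, *every closed event has probability $0$ or $1$*.

**Visible scales.** Fix a frame in which $\pi_A$ is isotropic. For finite $j\ge1$, let $2\eta_j$ be the least $\eta$ such that the closed $\eta$-neighborhood of some hyperplane has internal $\pi_X$- or $\pi_A$-measure greater than $2^{-j}$. Then $\frac12\ge\eta_1\ge\eta_2\ge\dots>0$.

Call a nonnegative number *visible* if it is at least $\eta_j^{\,j}$ for some $j$, and *negligible* otherwise. Positive constants are visible, and so are products of visible numbers. For any unit vector $u$, the numbers $|\langle u,x\rangle|$ and $|\langle u,a\rangle|$ are visible almost everywhere.

### 3.2 Few equations and flat pieces

We write $P_T$ for the orthogonal projection onto a subspace $T$.

**Lemma 10.** *Let $T(x)$ be a $(q+1)$-dimensional subspace for each $x$. Then $|P_{T(x)}a|$ is visible $\pi$-almost everywhere. Moreover, for every constant $\gamma>0$ there is a visible $\eta$ such that $\pi(|P_{T(x)}a|\le\eta)\le\gamma$ for all such maps $T$. The same holds with $X$ and $A$ exchanged.*

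*Proof.* Suppose that $|P_{T(x)}a|$ is negligible on a positive internal event. Condition on this event and let $\rho$ be given by Lemma 7. By (2), $\pi$-null sets are $\rho$-null. So some $L$ of operator norm $1$ makes $\rho_A$ isotropic.

We claim that the least singular value $\sigma$ of $L$ is visible. Let $u$ be a top right singular vector and $v$ a bottom left singular vector. Then
$$\frac{|\langle v,La\rangle|}{|La|}\le\frac{\sigma}{|\langle u,a\rangle|}.$$
For some visible $\zeta$, we have $|\langle u,a\rangle|\ge\zeta$ with $\rho$-probability greater than $1-1/(2D)$. Isotropy gives $1/D\le1/(2D)+\sigma^2/\zeta^2$, which proves the claim.

In the new frame, the projection of $La/|La|$ to $L^{-\mathsf T}T(x)$ has length at most $|P_{T(x)}a|/\sigma$, which is infinitesimal. Lemma 8 then gives $3\theta\ge(q+1)/(C_0D\ln^3D)$. This contradicts the choice of $q$.

If the uniform statement failed, saturation would give one $T$ with $\pi(|P_{T(x)}a|\le\eta_j^{\,j})\ge\gamma$ for all $j$. This contradicts the first part. ∎

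Let $\operatorname{vol}_k(A')$ be the largest $k$-volume of a parallelepiped spanned by $k$ vectors of $A'$. If $A'$ lies within $\tau$ of a $(k-1)$-dimensional subspace, then $\operatorname{vol}_k(A')\le k\tau$. Call a positive set *$k$-fat* if there is a visible $\eta$ such that all its positive subsets have $\operatorname{vol}_k\ge\eta$.

**Lemma 11.** *No subset of $A$ is $D$-fat.*

*Proof.* Suppose that $A'$ is $D$-fat with bound $\eta$. Then $\eta$ is infinitesimal, because $A'$ has positive subsets of arbitrarily small constant diameter. Fix a constant $s>0$ and put $\tau=\eta^{2s}$.

There is a positive $A''\subseteq A'$ whose positive subsets all have $\operatorname{vol}_D\ge\eta^s\operatorname{vol}_D(A'')$. Otherwise we could pass to subsets finitely many times and bring the volume below $\eta$.

Let $L$ send a maximum-volume $D$-tuple of $A''$ to the standard basis. By Cramer's rule, $|La|\le\sqrt D$ on $A''$. So in the frame $L$, every positive subset of $A''$ has $\operatorname{vol}_D\ge\eta^sD^{-D/2}$.

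In this frame, call a positive subset of $X$ or $A$ *thin* if it lies within $C\tau$ of a hyperplane for some constant $C$. Let $X^-$ and $A^-$ be internal sets equal, up to null sets, to the essential unions of the thin sets. By the previous paragraph, $A''\cap A^-$ is null.

For every $x$ and every constant $C$, the set $\{a\notin A^-:|\langle a,x\rangle|\le C\tau\}$ is null. So Lemma 9, applied to each thin subset of $X$, gives $\pi(X^-\times(A\setminus A^-))=0$. Symmetrically, $\pi((X\setminus X^-)\times A^-)=0$. The event $a\in A^-$ is therefore closed, and its probability is less than $1$. Hence *there are no thin sets*.

Scale $L$ to have norm $1$, and define $\sigma$, $u$ and $v$ as in Lemma 10. By isotropy in the original frame, $|\langle u,a\rangle|\ge1/\sqrt{2D}$ on a positive set. In the frame $L$, this set lies within $\sigma\sqrt{2D}$ of $v^\perp$. It is not thin, so $\sigma>\tau$.

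The change of frame multiplies distances from hyperplanes by at most $1/\sigma$. As there are no thin sets, $2\eta_j/\sigma>\tau$. Thus $\eta_j>\tau^2/2>\eta^{5s}$ for every $j$.

Finally, $\eta$ is visible, so $\eta\ge\eta_j^{\,j}$ for some $j$. Taking $s=1/(5j)$ gives $\eta>\eta$, a contradiction. ∎

**Lemma 12.** *For every visible $\zeta$, every positive subset of $A$ has a positive subset lying within $\zeta$ of a subspace of dimension at most $q$.*

*Proof.* Let $k$ be largest such that some set $A'$ is $k$-fat, say with bound $\eta$. Then $1\le k<D$ by Lemma 11.

It suffices to show that $k\le q$. In that case no set is $(q+1)$-fat, so every positive set has a positive subset with $\operatorname{vol}_{q+1}<\zeta^q$. Choosing vectors greedily shows that this subset lies within $\zeta$ of the span of at most $q$ of its vectors.

Fix a visible $\omega\le1$ and put $\tau=\omega\eta/(7D^{3/2})$. No set is $(k+1)$-fat. So by exhaustion, finitely many disjoint positive sets $A_i\subseteq A'$ with $\operatorname{vol}_{k+1}(A_i)\le\tau\eta$ cover half of $A'$. Let $W_i$ be spanned by a maximum-volume $k$-tuple of $A_i$. That volume is at least $\eta$, so $A_i$ lies within $\tau$ of $W_i$.

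Consider an $x$ with $|P_{W_i}x|\ge\omega$. The set $\{a\in A_i:|\langle a,x\rangle|\le4\sqrt D\,\tau\}$ lies within $6\sqrt D\,\tau/\omega$ of $W_i\cap x^\perp$. Its $k$-volume is less than $\eta$, so it is null. By Lemma 9, $\pi$-almost every pair with $a\in A_i$ therefore has $|P_{W_i}x|<\omega$.

Put $T(a)=W_i$ for $a\in A_i$. Then $\pi(|P_{T(a)}x|\le\omega)\ge\pi_A(A')/2$. As $\omega$ was an arbitrary visible number, Lemma 10 gives $k\le q$. ∎

### 3.3 Predicting signs

The next lemma provides our substitute for coordinates on a surface. The partition in it does not depend on the map $r$, and this is essential later.

**Lemma 13.** *After conditioning on a positive event, there is a projection $\psi$ onto $k\le q$ coordinates with the following property. For every constant $\gamma>0$, there are a finite partition of $A$ and a vector $b_\alpha$ for each class $\alpha$, such that every map $r:X\to\ker\psi$ satisfies*
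$$\pi\big(\operatorname{sign}\langle a,r(x)\rangle\ne\operatorname{sign}\langle b_{\alpha(a)},r(x)\rangle\big)\le\gamma.$$

*Proof.* Let $k\ge0$ be largest such that, for some $k$-dimensional subspaces $T(x)$, the number $|P_{T(x)}a|$ is negligible on a positive event. By Lemma 10, $k\le q$.

By the Cauchy–Binet formula, each $T(x)$ admits a projection $\psi$ onto $k$ coordinates with $|\psi(z)|\ge2^{-D}|z|$ for all $z\in T(x)$. Shrink the event so that $\psi$ is fixed, and condition on it.

A unit vector in $\ker\psi$ is at distance $\Omega_D(1)$ from $T(x)$. So for any unit vectors $r(x)\in\ker\psi$, the number $|\langle a,r(x)\rangle|$ is visible almost everywhere. Otherwise the subspaces $T(x)+\operatorname{span}r(x)$ would contradict the choice of $k$. By saturation, as in Lemma 10, one visible $\zeta$ satisfies
$$\pi(|\langle a,r(x)\rangle|\le\zeta)\le\gamma/3\tag{4}$$
for all such $r$. It is enough to treat these $r$, since zero vectors cause no sign errors.

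By Lemma 12 and exhaustion, finitely many disjoint sets $A_i$ cover all but $\gamma/3$ of $A$, each lying within $\zeta$ of a subspace $W_i$ of dimension at most $q$. For $a\in A_i$, put $\hat a=P_{W_i}a$. Take a simplicial partition of the vectors $\hat a$ in each $W_i$, with weights $\nu$ and a constant parameter $R$. This gives $\ell=O(R^q)$ classes in all. Let $b_\alpha$ be the vector $\hat a$ of any member of $\alpha$. The uncovered part of $A$ forms one more class, with arbitrary $b_\alpha$.

Given $r$, consider the pairs $(x,a)$ for which $r(x)^\perp$ crosses the simplex of $a$. They form a union of at most $\ell$ disjoint blocks, of total weight at most $1/R$. By (3), their probability is $O(R^{q\theta-1+\theta})=O(R^{-1/2})$. This is at most $\gamma/3$ for large $R$.

Outside this event, the event in (4) and the uncovered part of $A$, the three vectors $a$, $\hat a$ and $b_\alpha$ have the same sign on $r(x)$. ∎

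### 3.4 The contradiction

We work in the model of Lemma 13. We repeatedly partition $X$ according to the coordinates $\psi$, and show that each step reveals more about $a$ than Lemma 6 allows.

**Parameters.** Fix a large constant integer $M$, and put $\gamma=1/(100M(q+1))$. By the $\epsilon$-net theorem [13], there is a constant $N\ge D$ such that $N$ samples from any distribution form a $\gamma$-net for half-spaces with probability at least $\frac12$. Apply Lemma 13 with error $1/(100N^q(N+1))$. Write $\alpha$ for the class of $a$, and $b=b_\alpha$.

**The partitions.** Begin with a finite partition of $X$ on each class of which the vector $(\pi(\alpha\mid x))_\alpha$ varies by at most $0.01$ in $\ell_1$-norm. Refine it repeatedly. In each class, use a simplicial partition of the points $\psi(x)$, with weights $\pi_X$ and $R=M^2(q+1)^2$.

Let $\xi_m$ be the class of $x$ after $m$ steps. We will show that, for every $m$,
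$$I(\xi_{m+1};a\mid\xi_m)\ge0.9\ln(M/3)-\ln2.\tag{5}$$

This suffices. Each step multiplies the number of classes by $O_q(M^{2q})$. Summing (5), applying Lemma 6 and letting $m\to\infty$, we get
$$0.9\ln M\le\frac{2q\theta}{1-\theta}\ln M+O_q(1)\le\frac23\ln M+O_q(1).$$
This is false for large $M$. The rest of the section proves (5).

**Decomposing a half-space.** Write $\xi=\xi_m$, and let $\pi_\xi$ be the law of $x$ given $\xi$. In each positive class $\xi$, fix a set $Y$ of $N$ vectors such that:

- $Y$ is a $\gamma$-net for $\pi_\xi$ with respect to half-spaces;
- $Y$ spans the whole space;
- almost every $a$ is positive on all of $Y$.

A random sample has the last two properties almost surely, since hyperplanes are null and condition 2 holds. So such a set exists.

Call $S\subseteq Y$ a *basis* if $\psi$ maps it bijectively onto a basis of the $k$-dimensional coordinate space. For a vector $z$, let $r_S(z)\in\ker\psi$ be $z$ minus the unique vector of $\operatorname{span}S$ with the same image under $\psi$. For a vector $v$, put $v^S(z)=\langle v,r_S(z)\rangle$. This functional vanishes on $S$, and differs from $\langle v,z\rangle$ by a linear function of $\psi(z)$.

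Suppose that $a$ is positive on $Y$. The polyhedron
$$\{u:\langle a,y\rangle+\langle u,\psi(y)\rangle\ge0\text{ for all }y\in Y\}$$
contains $0$ and contains no line. At each vertex $u$, the functional $\langle a,z\rangle+\langle u,\psi(z)\rangle$ equals $a^S$ for some basis $S$. Write $0$ as a convex combination of at most $k+1$ vertices plus a recession direction. This gives
$$\langle a,z\rangle=\sum_i\lambda_ia^{S_i}(z)+g_a(z).\tag{6}$$
Here $\lambda_i\ge0$, the function $g_a$ is linear in $\psi(z)$, and $g_a$ and all the $a^{S_i}$ are nonnegative on $Y$.

Let $f_a(z)$ be the minimum of $b^{S_i}(z)$ over those $i$ for which $b^{S_i}\ge0$ on $Y$, with $\min\emptyset=+\infty$. For the null set of remaining $a$, put $g_a=0$ and $f_a=+\infty$. Since $Y$ is a $\gamma$-net,
$$\pi_\xi(g_a<0)\le\gamma,\qquad\pi_\xi(f_a<0)\le(q+1)\gamma.\tag{7}$$

There are at most $N^q(N+1)$ vectors $r_S(z)$ with $z\in Y\cup\{x\}$. Each is a function of $x$ alone, because $\xi$ and $Y$ are. So by Lemma 13, with probability at least $0.99$, the vectors $a$ and $b$ have the same sign on all of them. On this event, (6) and $\langle a,x\rangle<0$ imply
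$$g_a(x)<0\quad\text{or}\quad f_a(x)<0.\tag{8}$$

**Locating the point.** Put $a_1=a$, and draw fresh independent samples $a_2,\dots,a_M$ from the law of $a$ given $(\xi,\alpha)$. All of them share the vector $b$. Define
$$Z=\{z\in\xi:\ g_{a_1}(z)<0,\ \text{ or }\ f_{a_1}(z)<f_{a_j}(z)\text{ for all }j\ge2\}.$$
This set has three properties.

1. *It contains $x$ with probability at least $0.97$.* By the choice of the initial partition, the joint law of $(x,a_2,\dots,a_M)$ is within $0.01$ in total variation of one in which $x$ is independent of $(a_2,\dots,a_M)$ given $\xi$. So by (7), the probability that $f_{a_j}(x)<0$ for some $j\ge2$ is at most $M(q+1)\gamma+0.01=0.02$. Combine this with (8).

2. *Its expected $\pi_\xi$-measure is at most $\gamma+1/M$.* Given $(\xi,\alpha)$, the $a_j$ are exchangeable, and at each $z$ at most one $f_{a_j}$ is strictly smallest. The term $\gamma$ comes from (7).

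3. *Membership in $Z$ is determined by the signs of at most $M(q+1)^2$ linear functions of $\psi(z)$.* These are $g_{a_1}$ and the relevant differences $b^S-b^{S'}$, in which the term $\langle b,z\rangle$ cancels.

Let $Z^*$ be the union of the classes of step $m+1$ that meet $Z$. For null classes $\xi$, take $Z^*=\emptyset$. Properties 2 and 3 give
$$\mathbb E\,\pi_\xi(Z^*)\le\gamma+\frac1M+\frac{M(q+1)^2}R<\frac3M.$$

The event $\xi_{m+1}\subseteq Z^*$ has probability greater than $0.9$. If $\xi_{m+1}$ were independent of $(a_1,\dots,a_M)$ given $\xi$, its probability would be less than $3/M$. So (2) gives
$$I(\xi_{m+1};a_1,\dots,a_M\mid\xi)\ge0.9\ln(M/3)-\ln2.$$
The left side equals $I(\xi_{m+1};a\mid\xi)$, because $a_2,\dots,a_M$ are generated from $(\xi,a)$ and independent randomness. This proves (5), and with it Theorem 5. ∎

## 4 Large Bicliques and Small ε-t-Nets

### 4.1 Upper bounds

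*Proof of the first part of Theorem 1.* Apply Theorem 5 to $\pi=w(\cdot\mid E)$. Since $w(B)^{1-\theta}\le\pi(B)\le w(B)/\epsilon$, we have $w(B)\ge\epsilon^\beta$.

Take a simplicial partition of the points of $B$ with $R=2/\delta$. The pairs $(p,h)\in B$ for which the boundary of $h$ crosses the simplex of $p$ have weight at most $\frac\delta2w(B)$. For every other edge in $B$, the whole simplex lies in $h$. These other edges have weight at least $\frac\delta2w(B)$, and there are $O_d(1)$ simplices. So one simplex $\Delta$ satisfies
$$\mu(\Delta)\cdot\nu\{h:\Delta\subseteq h\}\ge c_d\epsilon^\beta.\tag{9}$$
The points in $\Delta$ and the half-spaces containing $\Delta$ form the required biclique. ∎

*Proof of the first part of Theorem 2.* Let $\mu$ be uniform. Let $H$ contain one half-space for each subset of at least $\epsilon n$ points that a half-space cuts off. Call a simplex *heavy* if it contains at least $c_d\epsilon^\beta n\ge t$ points.

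By (9), for every distribution $\nu$ on $H$, some heavy simplex lies in a $\nu$-fraction at least $c_d\epsilon^\beta$ of the half-spaces. By the minimax theorem, there is then a distribution on heavy simplices under which each $h\in H$ contains the random simplex with probability at least $c_d\epsilon^\beta$.

The ranges $\{\Delta:\Delta\subseteq h\}$ have VC-dimension $O_d(1)$, since membership depends on the signs at $d+1$ or fewer vertices. By [13], there is a family of $O_d(\epsilon^{-\beta}\log\frac1\epsilon)$ heavy simplices with a member inside every $h\in H$. Choose $t$ points in each simplex. ∎

### 4.2 Lower bounds

We lift a standard grid construction (compare [3, 5]). Let $m$ be largest with $(m+1)(m+4)/2\le d$, so that $m+4>\sqrt{2d}$.

Take the points $(u,y)\in[N]^m\times[2mN^2]$. Take the hyperplanes $y=\langle v,u\rangle+s$ with $v\in[N]^m$ and $s\in[mN^2]$. Each hyperplane contains a fraction $\epsilon=1/(2mN^2)$ of the points. Incidence is equivalent to $(y-\langle v,u\rangle-s)^2<\frac12$. This is a half-space condition on the $(m+1)(m+4)/2$ nonconstant monomials of degree at most two in $(u,y)$.

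Suppose that some points on one of these hyperplanes span a $j$-flat. Then there are at most $N^j$ of them, and at most $N^{m-j}$ of the hyperplanes contain them all. So every biclique has at most $N^m$ edges, and its weight is $O_m(\epsilon^{(m+4)/2})$. Letting $N\to\infty$ completes Theorem 1.

Next take $j=\lfloor m/2\rfloor$ and $t=N^j+1$. A $t$-set lies in at most $N^{m-j-1}$ hyperplanes, so every $\epsilon$-$t$-net has at least $N^{j+3}$ members. Also $n/t\ge N^{m+2-j}$. Both quantities are $\Omega_m(\epsilon^{-m/4})$, which completes Theorem 2. ∎

## 5 Applications

### 5.1 Zarankiewicz's problem

*Proof of Corollary 3.* Every biclique has fewer than $tn$ edges. So Theorem 1, with uniform weights, gives $c_d\epsilon^\beta n^2<tn$. Hence $\epsilon n^2=O_d(t^\theta n^{2-\theta})$. ∎

### 5.2 Detecting a containment

We prove the first part of Theorem 4. Fix a large constant $R=R(d)$, and consider a subproblem $(P,H)$. If $|P|$ is below a suitable constant, use brute force. Otherwise compute a simplicial partition of $P$ with parameter $R$.

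If some half-space contains a whole simplex, answer yes. If not, every half-space that meets a simplex crosses it with its boundary. Moreover, an open half-space meets a simplex exactly when it contains one of its vertices.

Group the half-spaces by the set of vertices they contain. There are $R^{O_d(1)}$ groups. Weight the classes and the groups in proportion to their sizes. Number the vertices of each simplex from $0$ to $d$, allowing repetitions. Let $E_l$ consist of the pairs (class, group) for which the group contains vertex $l$ of the simplex of the class.

Each $E_l$ is a containment graph of density at most $1/R$, with $R^{O_d(1)}$ edges. Every containment in $(P,H)$ belongs to a pair in some $E_l$.

We cover $E_l$ greedily by blocks. Apply Theorem 5 to the uniform distribution $\pi$ on the edges not yet covered. The resulting block has $w(B)\le1/(\delta R)$, and therefore
$$w(B)^{1-\theta/2}\le(\delta R)^{-\theta/2}\,\pi(B).$$
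Over the whole process, the fractions $\pi(B)$ sum to at most $1+\ln|E_l|$. So for large $R$, the blocks chosen for all $l$ satisfy
$$\sum_Bw(B)^{1-\theta/2}=O_d(R^{-\theta/2}\log R)\le\tfrac12.\tag{10}$$
They are found in constant time by exhaustive search. We recurse on the points and half-spaces of each block.

A subproblem costs $O(|P|+|H|)$ time, apart from its recursive calls. This is $O\big(n^{\theta/2}(|P||H|)^{1-\theta/2}\big)$. By (10), the sum of $(|P||H|)^{1-\theta/2}$ at least halves from one level of the recursion to the next. The total time is therefore $O(n^{\theta/2}\cdot n^{2-\theta})=O(n^{2-\theta/2})$.

### 5.3 Closest pairs, diameter and spanning trees

Under the lifting $p\mapsto(p,|p|^2)$, the conditions $|p-p'|<r$ and $|p-p'|>r$ become containments in open half-spaces of $\mathbb R^{d+1}$. So the decision versions of bichromatic closest pair and diameter take time $T(n)=O(n^{2-1/(2\beta(d+1))})$.

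Halving both point sets splits either problem into four problems of half the size. Chan's randomized reduction [7] then solves the optimization problem in expected time $O(T(n))$.

Finally, a bound $O(n^\alpha)$ with $\alpha>1$ for bichromatic closest pair yields the same bound for Euclidean minimum spanning trees [1]. This completes the proof of Theorem 4. ∎

## 6 Discussion and Open Problems

The optimal biclique exponent lies between $\sqrt{d/2}$ and $O(\sqrt d\log^{3/2}d)$. The logarithms come only from Lemma 8, and we expect that they can be removed.

Our bounds improve on the earlier ones only for large $d$. The proof gives no value for $\delta(d)$, and hence none for the constant $R(d)$ used by the algorithm. An effective proof would be of interest.

We do not know whether weak $\epsilon$-nets for convex sets also have exponent $\tilde O(\sqrt d)$; see [4] for recent lower bounds. Our argument does not prove this. Lemma 9 discards directions that do not affect signs, whereas a point of a weak net may have to lie exactly on a lower-dimensional convex set.
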